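# The four tail exponents of integrable rational functions in free variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miyagawa proved that a rational function of free semicircular variables, or of free Haar unitaries, is bounded as soon as it lies in $L^2$. We show that the sharp exponent is $3/2$, and we determine what happens for every $p\ge1$. If such a function $f$ is integrable and unbounded, then $\tau(|f|>\lambda)\sim c\lambda^{-\alpha}$, where $\alpha$ is one of $3/2,\ 4/3,\ 6/5,\ 12/11$. All four values occur. This classifies the vanishing orders of spectral measures of matrix polynomials in these variables, with no flatness assumption. It also classifies the Novikov–Shubin invariants greater than $1$ over virtually free groups.

## 1. Introduction

Let $s=(s_1,\dots,s_d)$ be a standard free semicircular system, and let $u=(u_1,\dots,u_d)$ be free Haar unitaries. Let $\mathcal D(s)$ and $\mathcal D(u)$ be the division closures of the $*$-algebras they generate, taken in the algebra $L^0$ of affiliated operators. These are skew fields [MSY, Li], closed under adjoints. Their elements are called *rational functions*. For a rectangular matrix $f$ over $L^0$ we write $\tau$ also for $\operatorname{Tr}\otimes\tau$, and we put
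$$N_f(\lambda)=\tau\big(1_{(\lambda,\infty)}(|f|)\big).$$

### Previous results

Miyagawa [M2] proved that
$$\mathcal D(s)\cap L^2\subset L^\infty,\qquad \mathcal D(u)\cap L^2\subset L^\infty .$$
He observed that $L^2$ cannot be replaced by $L^1$, and he credits to Tao Mei the question of when $L^p$-integrability forces boundedness. Collins, Kitagawa, Miyagawa, Yuan and Zhong [CKMYZ] have since used the $L^2$ theorem to prove that the spectrum of a polynomial in $s$ is the support of its Brown measure. Yin [Y] has generalized the underlying rationality criterion of [M1]. To my knowledge, the exponent $2$ has not been improved.

The problem is closely related to the vanishing of spectral measures. For matrix polynomials the local exponents are rational, by Sauer [Sa] and Shlyakhtenko–Skoufranis [SS]. For operator-valued semicircular elements satisfying a flatness condition, Alt, Erdős and Krüger [AEK] proved that the only singularities of the density are square-root edges and cubic-root cusps. Linearizations of polynomials are generally not flat. Singularities at the origin in centred non-flat models are studied in [KR, Ka].

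### New results

**Theorem 1.** *Let $\mathcal D=\mathcal D(s)$ or $\mathcal D(u)$. Let $f$ be a matrix over $\mathcal D$ with $N_f(\lambda)=o(1/\lambda)$; this holds in particular if $f\in L^1$. Then either $f$ is bounded, or*
$$N_f(\lambda)\sim c\,\lambda^{-\alpha}\quad(\lambda\to\infty),\qquad c>0,\qquad \alpha\in\Big\{\frac32,\ \frac43,\ \frac65,\ \frac{12}{11}\Big\}.$$
*If $d\ge2$, each of the four exponents is attained by an element of $\mathcal D$.*

For example, with $c_0=(s_1+\mathrm i s_2)/\sqrt2$, the four exponents are attained in order by
$$(2-s_1)^{-1},\qquad (1-c_0)^{-1},\qquad (2-s_1)^{-1}(2-s_2)^{-1},\qquad (2-s_3)^{-1}(1-c_0)^{-1}.$$

**Corollary 2.** *We have $\mathcal D\cap L^{3/2}\subset L^\infty$. Hence, for $f\in\mathcal D$ and $p\ge3/2$, the spectrum of $f$ is the set of $\lambda$ for which $\lambda-f$ has no inverse in $L^p$. If $d\geq2$, there are exactly five different spaces $\mathcal D\cap L^p$ with $1\le p\le\infty$, one for each of the ranges*
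$$[1,\tfrac{12}{11}),\quad[\tfrac{12}{11},\tfrac65),\quad[\tfrac65,\tfrac43),\quad[\tfrac43,\tfrac32),\quad[\tfrac32,\infty].$$

**Corollary 3.** *Let $A$ be a matrix over $\mathcal D$, or over the complex group algebra of a finitely generated virtually free group. Put $m_A(\varepsilon)=\tau(1_{(0,\varepsilon)}(|A|))$. If $m_A(\varepsilon)=o(\varepsilon)$, then either $m_A$ vanishes near $0$, or $m_A(\varepsilon)\sim c\,\varepsilon^\alpha$ with $c>0$ and $\alpha$ in the list of Theorem 1.*

Thus a finite Novikov–Shubin invariant $\liminf_{\varepsilon\to0}\log m_A(\varepsilon)/\log\varepsilon$ that exceeds $1$ takes one of four values. Taking $A=H-E$ with $H$ self-adjoint and $E\in\mathbb R$ describes the spectral measure of $H$ near $E$. The exponents $3/2$ and $4/3$ are those of the edge and the cusp in [AEK]. Without flatness exactly two more appear. We do not classify exponents $\alpha\le1$. There are infinitely many of them, as the powers of $s_1^{-1}$ show.

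### Method and credit

Following Duchamp–Reutenauer [DR] and Miyagawa [M1, M2], we encode the Fourier coefficients of $f$ by a tuple of matrices. The free Hilbert transform of Mei and Ricard [MR] lets us do this in $L^p$ for $p>1$.

Each irreducible block of the tuple that causes unboundedness has a weight, equal to $1/3$ or $1/2$ (Section 4). Integrability allows at most two layers of such blocks (Section 3). When two blocks interact, their weights add (Section 5). It follows that $2/\alpha-1\in\{\frac13,\frac12,\frac23,\frac56\}$.

The factorization (6) below is in the spirit of Lehner [Le]. The edge/cusp alternative and the constant $\psi$ in Section 4 are modelled on [AEK]. Proposition 9(d) extends the circular case of the resolvent bound in [HKS].

## 2. Preliminaries

Until Section 6.2 we work with $s$. The algebra $\mathcal M=W^*(s)$ acts on the full Fock space $\mathcal F=L^2(\mathcal M)$ with vacuum $\Omega$. We have $s_i=l_i+l_i^*$ and $l_i^*l_j=\delta_{ij}$. Tensor signs between scalar matrices and operators on $\mathcal F$ are omitted. The parameter $t$ ranges over $(0,\frac12]$, and the constants in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on it.

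### 2.1 Wick calculus

For a word $w=i_1\cdots i_n$ and a tuple $a$, put $a_w=a_{i_1}\cdots a_{i_n}$, and let $\bar w$ be the reversed word. The Wick polynomials
$$U_w=\sum_{w=w'w''}l_{w'}\,(l^*)_{w''}$$
form a basis of $\mathbb C\langle s\rangle$ that is orthonormal in $L^2$. They satisfy $U_w^*=U_{\bar w}$ and
$$U_{wi}U_{jv}=U_{wijv}+\delta_{ij}U_wU_v.\tag{1}$$

A *series* is a formal sum $C=\sum_wC[w]z_w$ in noncommuting variables $z_1,\dots,z_d$, with coefficients in a fixed space of rectangular complex matrices. We write $C_n$ for its homogeneous part of degree $n$, and $\|C\|_2^2=\sum_w\operatorname{Tr}C[w]^*C[w]$. We call $C$ *decaying* if $\|C_n\|_2$ decays exponentially. Sums and products of decaying series are decaying.

A matrix $f$ over $L^1$ is determined by its Fourier series $\hat f$, where $\hat f[w]=\tau(U_w^*f)$ entrywise.

For decaying $C$, let $C(l)$ and $C(l^*)$ be obtained by substituting $l_i$ or $l_i^*$ for $z_i$. Let $W(C)=\sum_w C[w]U_w$. Summed by degree, all three converge in norm, because
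$$\|C_n(l)\|,\ \|C_n(l^*)\|\le\|C_n\|_2,\qquad \|W(C_n)\|\le(n+1)\|C_n\|_2.\tag{2}$$
The last bound is the Haagerup–Bożejko inequality [Bo], applied entrywise. The two substitutions are multiplicative, and $W(C)$ is the matrix over $\mathcal M$ with Fourier series $C$.

Put $C^\circ=W(C)-C(l)-C(l^*)$. Sorting the terms of $U_{ww'w''}$ by the position of the cut gives, for decaying $A,C,A'$,
$$W(ACA')=A(l)C(l)W(A')+W(A)C(l^*)A'(l^*)+A(l)C^\circ A'(l^*).\tag{3}$$

### 2.2 An index

Let $L^{1+}=\bigcup_{p>1}L^p$. For a matrix $f$ over $L^{1+}$ define
$$\kappa(f)=\inf\{2/p-1:\ 1<p\le2,\ f\in L^p\}\in[0,1).$$
This is the maximum of the indices of the entries of $f$. It does not increase under multiplication by matrices over $\mathcal M$. Also $\kappa(f+g)\le\max(\kappa(f),\kappa(g))$, with equality if $\kappa(f)\neq\kappa(g)$.

The next lemma gives lower bounds for $\kappa$, and the one after it gives upper bounds.

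**Lemma 4.** *Let $f$ be a matrix over $L^{1+}$.*

*(a) $\sum_{n\le N}\|\hat f_n\|_2^2=o(N^3)$.*

*(b) Suppose that matrices $x_t$ over $\mathcal M$ satisfy*
$$|\tau(x_t^*f)|\gtrsim t^{-\gamma},\qquad\|x_t\|_2^2\lesssim t^{-\gamma},\qquad\|x_t\|^2\lesssim t^{-1-\gamma}.$$
*Then $\kappa(f)\ge\gamma$.*

*Proof.* Let $f\in L^p$ with $1<p\le 2$, and put $k=2/p-1<1$. Hölder's inequality gives
$$|\tau(x^*f)|\le\|f\|_p\|x\|_2^{1-k}\|x\|^k.$$
For (a), take $x=W(\sum_{n\le N}\hat f_n)$. Then $\tau(x^*f)=\|x\|_2^2$, and $\|x\|\le(N+1)^{3/2}\|x\|_2$ by (2). Hence $\|x\|_2^2\le\|f\|_p^2(N+1)^{3k}$.

For (b), the same inequality gives $t^{-\gamma}\lesssim t^{-(\gamma+k)/2}$, so $k\ge\gamma$. ∎

**Lemma 5.** *Let $F',F''$ be matrices over $L^0$, and let $X$ be a matrix over $\mathcal M$. Let $\gamma',\gamma''>0$ with $\gamma=\gamma'+\gamma''<1$. Suppose that $e'_t,e''_t$ are projections over $\mathcal M$, increasing in $t$, of trace $O(t)$, and that*
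$$\|F'(1-e'_t)\|^2\lesssim t^{-1-\gamma'},\qquad\|(1-e''_t)F''\|^2\lesssim t^{-1-\gamma''},\qquad\|e'_tXe''_t\|^2\lesssim t.$$
*Then $F'XF''\in L^{1+}$ and $\kappa(F'XF'')\le\gamma$.*

*Proof.* Put $p_0=1-e'_{1/2}$ and $p_j=e'_{2^{-j}}-e'_{2^{-j-1}}$ for $j\geq1$. Define $q_k$ from $e''$ in the same way. Let $m=\max(j,k)$. The operator $g_{jk}=F'p_jXq_kF''$ has support of trace $O(2^{-m})$, and
$$\|g_{jk}\|^2\lesssim2^{\,j(1+\gamma')+k(1+\gamma'')-\min(j,k)}\le2^{\,m(1+\gamma)}.$$
So $\sum_{j,k}\|g_{jk}\|_p<\infty$ for $1\le p<2/(1+\gamma)$. The square partial sums converge in measure to $F'XF''$, which therefore lies in $L^p$. ∎

This proof works in any tracial von Neumann algebra.

## 3. Reduction to tuples of matrices

### 3.1 Tails are powers

The following is a version for rational functions of the algebraicity results in [Sa, SS]. Put
$$\varphi_f(\eta)=\tau\big(\eta^2|f|^2(1+\eta^2|f|^2)^{-1}\big).$$

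**Lemma 6.** *Let $f\ne0$ be a matrix over $\mathcal D(s)$. Then $\varphi_f(\eta)\sim c\,\eta^\alpha$ as $\eta\downarrow0$, for some $c>0$ and $0<\alpha\le2$. If $\alpha=2$, then $f\in L^2$. If $\alpha<2$, then $N_f(\lambda)\sim c'\lambda^{-\alpha}$ with $c'>0$.*

*Proof.* By linearization [MSY], $f=aK^{-1}b$, where $a,b$ are scalar matrices and $K$ is an affine pencil in $s$ that is invertible over $L^0$. Hence
$$h:=\begin{pmatrix}0&f\\f^*&0\end{pmatrix}=v^*H^{-1}v,\qquad H=\begin{pmatrix}0&K^*\\K&0\end{pmatrix}=A_0+\sum_iA_is_i,\qquad v=\begin{pmatrix}a^*&0\\0&b\end{pmatrix}.$$
For $\varepsilon,\eta>0$, put $h_\varepsilon=v^*(H-\mathrm i\varepsilon)^{-1}v$ and $\zeta=\mathrm i\varepsilon+\mathrm i\eta vv^*$. Then
$$(1-\mathrm i\eta h_\varepsilon)^{-1}=1+\mathrm i\eta\,v^*(H-\zeta)^{-1}v.$$
These operators are contractions, since $\operatorname{Im}h_\varepsilon\ge0$. As $\varepsilon\downarrow0$ they converge in measure to $(1-\mathrm i\eta h)^{-1}$, so their traces converge.

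By [HRS], $M=(\mathrm{id}\otimes\tau)(H-\zeta)^{-1}$ is the unique solution with $\operatorname{Im}M>0$ of
$$M^{-1}=A_0-\zeta-\sum_iA_iMA_i.$$
By the Tarski–Seidenberg theorem, $M$ is a semialgebraic function of $(\varepsilon,\eta)$. Limits of semialgebraic functions in one of their variables are semialgebraic. Hence
$$2\varphi_f(\eta)=\operatorname{Re}\tau\big(1-(1-\mathrm i\eta h)^{-1}\big)$$
is semialgebraic, and its Puiseux expansion gives $\varphi_f(\eta)\sim c\,\eta^\alpha$. Since $\varphi_f(\eta)\to0$ and $\eta^{-2}\varphi_f(\eta)\uparrow\|f\|_2^2$, we have $0<\alpha\le2$, and $f\in L^2$ if $\alpha=2$.

Let $\alpha<2$, and put $V(y)=\tau(|f|^21_{[0,y]}(|f|^2))$. Then
$$\int\frac{dV(y)}{x+y}=\varphi_f(x^{-1/2})\sim c\,x^{-\alpha/2}\qquad(x\to\infty).$$
Karamata's Tauberian theorem for Stieltjes transforms [BGT, §1.7] gives $V(y)\sim c_1y^{1-\alpha/2}$ with $c_1>0$. Integrating by parts,
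$$N_f(\lambda)=\int_{(\lambda^2,\infty)}y^{-1}\,dV(y)\sim c_1(2/\alpha-1)\lambda^{-\alpha}.\qquad∎$$

### 3.2 Realization in $L^p$

We identify a tuple $B=(B_1,\dots,B_d)$ of square complex matrices with the series $\sum_i B_iz_i$, so that $(1-B)^{-1}=\sum_wB_wz_w$. We call $B$

- *integrable* if $(1-B)^{-1}=\hat F$ for some matrix $F=F_B$ over $L^{1+}$;
- *stable* if $(1-B)^{-1}$ is decaying, or equivalently (by submultiplicativity) if $\|B^n\|_2\to0$;
- *critical* if the $B_i$ have no common nontrivial invariant subspace, and $\sum_i B_i^*QB_i=Q$ for some $Q>0$.

All three properties are invariant under simultaneous similarity.

**Lemma 7.** *Let $0\neq f\in\mathcal D(s)\cap L^{1+}$. There are an integrable tuple $B$, a row $\beta$ and a column $\beta'$ such that $f=\beta F_B\beta'$ and $\kappa(f)=\kappa(F_B)$.*

*Proof.* Let $R_i$ be the right annihilation operators on $\mathcal F$. We use two known results.

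- If $a\in\mathcal D(s)\cap\mathcal M$, then $[R_i,a]$ has finite rank on $L^2$ [M1, Theorems 3.1 and 4.5].
- In a tracial free product, the projection onto the reduced words that begin in a given factor is bounded on $L^p$ for $1<p<\infty$ [MR, Theorem 3.5].

Fix $p\in(1,2]$ with $f\in L^p$.

*The shifts are bounded on $L^p$.* Adjoin another free semicircular $s_0=l_0+l_0^*$. For a real unit vector $h\in\mathbb R^{d+1}$, put $l(h)=\sum_i h_il_i$. After an orthogonal change of generators, the second result says that $l(h)l(h)^*$, as a map on $L^2$, extends boundedly to $L^p$. By polarization, so does $l_0l_i^*+l_il_0^*$. Composing with $l_0l_0^*$, so does $l_0l_i^*$.

For $x\in L^2(\mathcal M)$ we have $l_i^*x=\mathbb E_{\mathcal M}(s_0\cdot l_0l_i^*x)$ and $R_ix=(l_i^*(x^*))^*$. So $l_i^*$ and $R_i$ extend boundedly to $L^p(\mathcal M)$. They replace the coefficient $\hat x[w]$ by $\hat x[iw]$ and $\hat x[wi]$, respectively.

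*The Hankel matrix has finite rank.* Here we follow [M2, Lemma 3.1]. The elements $a=(1+ff^*)^{-1}$ and $af$ are bounded and rational. Since $L^2$ is dense in $L^p$, the commutators $[R_i,a]$ and $[R_i,af]$ have finite rank on $L^p$. For a polynomial $x$, put $K_ix=R_i(fx)-fR_i(x)$. Then
$$aK_ix=[R_i,af]x-[R_i,a](fx).$$
Multiplication by $a$ is injective, so $K_i$ has finite rank.

The Fourier coefficients of $K_iU_v$ are $w\mapsto\hat f[wi\bar v]$. This follows from (1) when $f$ is a Wick polynomial, and by linearity and continuity for all $f\in L^p$. Hence the matrix $(\hat f[wv])_{w,v}$ has finite rank.

*Realization.* By the minimal realization theorem [BR, Chapter 2], $\hat f[w]=\beta B_w\beta'$, where the rows $\beta B_v$ span all rows and the columns $B_{v'}\beta'$ span all columns. So each entry of $w\mapsto B_w$ is a finite linear combination of functions $w\mapsto\hat f[vwv']$. These are the Fourier coefficients of iterated shifts of $f$. Thus $F_B$ exists and lies in $L^p$ for every $p\in(1,2]$ with $f\in L^p$. Finally $f=\beta F_B\beta'$, since both sides have the same Fourier series. ∎

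### 3.3 There are at most two critical layers

**Lemma 8.** *An integrable tuple is similar to a block upper triangular tuple with five diagonal blocks, some of which may be absent. Blocks $1,3,5$ are stable. Blocks $2,4$ are direct sums of critical tuples.*

*Proof.* For a vector $\xi$ and $0\le\rho<1$, put $G_\xi(\rho)=\sum_w\rho^{|w|}\|B_w\xi\|^2$. It equals $\sum_n\rho^n\langle\Phi^n(1)\xi,\xi\rangle$, where $\Phi(Z)=\sum_i B_i^*ZB_i$, so it is a rational function of $\rho$. By Lemma 4(a) it is $o((1-\rho)^{-3})$. Its pole at $1$ therefore has order at most $2$. Also
$$G_\xi(\rho)=\|\xi\|^2+\rho\sum_iG_{B_i\xi}(\rho).\tag{4}$$

Let $\mathcal V_k$ be the subspace of vectors $\xi$ with $G_\xi(\rho)=O((1-\rho)^{-k})$. By (4), the subspaces $\mathcal V_0\subset\mathcal V_1\subset\mathcal V_2$ are invariant. The last is the whole space, and $B$ is stable on $\mathcal V_0$.

For $k=1,2$, the limit $\lim_{\rho\uparrow1}(1-\rho)^kG_\xi(\rho)$ is a positive semidefinite Hermitian form on $\mathcal V_k$ with null space $\mathcal V_{k-1}$. By (4), it defines an inner product on $\mathcal V_k/\mathcal V_{k-1}$ in which the induced tuple satisfies
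$$\sum_iB_i^*B_i=1.\tag{5}$$

It remains to split a tuple satisfying (5). Let $\mathcal N$ be the sum of all its minimal invariant subspaces. Then $\mathcal N$ is a direct sum of some of them, and on each of them the tuple is critical.

Let $\pi$ be the orthogonal projection onto $\mathcal N^\perp$. Then $0\le\Phi(\pi)\le1$ and $\Phi(\pi)$ vanishes on $\mathcal N$, so $\Phi(\pi)\le\pi$. Hence $\Phi^n(\pi)$ decreases to some $Z=\Phi(Z)$ with $0\le Z\le\pi$. The kernel of a positive semidefinite fixed point of $\Phi$ is invariant under the $B_i$. If $Z\ne0$, then $\ker(\|Z\|-Z)$ is a nonzero invariant subspace orthogonal to $\mathcal N$, which is impossible. So $\Phi^n(\pi)\to0$, and the tuple induced on the quotient by $\mathcal N$ is stable. ∎

## 4. One critical block

For a tuple $B$, put $T=\sum_i B_il_i$ and $S=\sum_i B_il_i^*$, and
$$L=(1-S)(1-T)=1+\sum_iB_i^2-\sum_iB_is_i.\tag{6}$$
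If $B$ is stable, then $W((1-B)^{-1})=\sum_{j,k}T^jS^k=(1-T)^{-1}(1-S)^{-1}$ is a bounded inverse of $L$.

If $B$ is integrable, then $F=F_B$ is the inverse of $L$ over $L^0$. Indeed, by (1), the coefficient of $\sum_i B_is_iF$ at $w$ is $\sum_i B_i^2B_w+1_{w\ne\emptyset}B_w$. So $LF=1$, and one-sided inverses over $L^0$ are two-sided.

The adjoint tuple $B^*=(B_1^*,\dots,B_d^*)$ is then integrable too. Passing to it replaces $(T,S,L,F)$ by $(S^*,T^*,L^*,F^*)$.

Now let $B$ be critical, and define
$$\Phi(Z)=\sum_i B_i^*ZB_i,\qquad\Psi(Z)=\sum_i B_iZB_i^*,\qquad\Theta(Z)=\sum_i B_iZB_i.$$
We recall two Perron–Frobenius facts.

First, the fixed space of $\Phi$ is $\mathbb CQ$. Indeed, if $Z=Z^*$ is fixed, choose $c\in\mathbb R$ so that $cQ-Z$ is positive semidefinite and singular. Its kernel is invariant, so $Z=cQ$.

Second, $\Psi$ preserves the compact convex set $\{Z\ge0:\operatorname{Tr}QZ=1\}$, so it has a fixed point $P$ there. The kernel of $P$ is invariant under the $B_i^*$, so $P>0$. Hence $B^*$ is critical, and $P$ is unique up to a scalar.

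**Definition.** A critical tuple is a *cusp*, of weight $\gamma=\frac12$, if $PQ$ lies in the range of $1-\Theta$. Otherwise it is an *edge*, of weight $\gamma=\frac13$.

A similarity conjugates $PQ$, and passing to $B^*$ replaces $PQ$ by its adjoint. Neither operation changes the weight. By a similarity we can arrange either $P=1$ or $Q=1$.

For $0\le r<1$ the tuple $rB$ is stable. Put
$$F_r=W((1-rB)^{-1})=(1-rT)^{-1}(1-rS)^{-1}.$$
If $B$ is integrable, then $F_r\to F$ in $L^1$ as $r\uparrow1$. This is because the free Ornstein–Uhlenbeck maps $U_w\mapsto r^{|w|}U_w$ are unital, completely positive and trace preserving [VDN, §2.6], hence contractive on $L^1$.

**Proposition 9.** *Let $B$ be critical and integrable, of weight $\gamma$, with $\sum_i B_iB_i^*=1$. Let $e_t$ be the spectral projection of $|L|$ for $[0,t^{(1+\gamma)/2}]$. Then:*

*(a) $\|(1-T)e_t\|\lesssim t^{(1-\gamma)/2}\le t^{1/4}$;*

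*(b) $\|(1-S^*)(1-T)e_t\|\lesssim t^{1/2}$;*

*(c) $\tau(e_t)\lesssim t$;*

*(d) $\|F_r\|^2\lesssim t^{-1-\gamma}$ for $r=1-t^\gamma$;*

*(e) $\kappa(F)=\gamma$.*

Parts (d) and (e) are invariant under similarity, so they hold without the normalization.

*Proof.* Let $n$ be the size of $B$. We have $P=1$, and we scale $Q$ so that $\operatorname{Tr}Q=1$. For a scalar matrix $Z$,
$$T^*ZT=\Phi(Z),\qquad SZS^*=\Psi(Z),\qquad SZT=\Theta(Z).$$

*Three identities.* Since $S^*$ is an isometry, every $y\in\mathbb C^n\otimes\mathcal F$ satisfies
$$\|(1-S^*)y\|^2=2\operatorname{Re}\langle(1-S)y,y\rangle.\tag{7}$$

The map $\Phi$ is the Hilbert–Schmidt adjoint of $\Psi$, so the range of $1-\Psi$ is $\{Z:\operatorname{Tr}QZ=0\}$. Every $Z$ can therefore be written as $\operatorname{Tr}(QZ)1+Z_1-SZ_1S^*$ with a scalar matrix $Z_1$. Hence
$$\langle Zy,y\rangle=\operatorname{Tr}(QZ)\|y\|^2+O\big(\|y\|\,\|(1-S^*)y\|\big).\tag{8}$$

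Finally, expanding the squares and using $\sum_i B_iB_i^*=1$ gives
$$\sum_i\|ZB_i-B_i^*\Theta(Z)\|_2^2=\|Z\|_2^2-\|\Theta(Z)\|_2^2.\tag{9}$$

*Proof of (a) and (b).* Let $\xi$ be a unit vector in the range of $e_t$. Put
$$b=t^{(1+\gamma)/2},\qquad y=(1-T)\xi,\qquad\theta=\|y\|,\qquad\varepsilon=\|(1-S^*)y\|.$$
Then $\theta\lesssim1$. Since $(1-S)y=L\xi$, identity (7) gives $\varepsilon^2\le2b\theta$. So both (a) and (b) follow once we show $\theta\lesssim t^{(1-\gamma)/2}$.

Suppose that $B$ is an edge. The map $\Theta$ is symmetric for the bilinear form $\operatorname{Tr}(Z_1Z_2)$, and $Q$ is not in the range of $1-\Theta$. So there is $J=\Theta(J)$ with $\operatorname{Tr}QJ\ne0$. By (9), $JB_i=B_i^*J$ for all $i$. Thus $JL=(1-T^*)J(1-T)$, and
$$\langle Jy,y\rangle=\langle JL\xi,\xi\rangle=O(b).$$
By (8), $\theta^2\lesssim b+\theta\varepsilon\lesssim b+\theta\sqrt b$. Hence $\theta\lesssim b^{1/2}=t^{1/3}$.

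Suppose that $B$ is a cusp. Write $Q=Y-Y'$ with $Y'=\Theta(Y)$, and put
$$\psi=\operatorname{Tr}Q(Y+Y^*-Q)=\|Y\|_2^2-\|Y'\|_2^2.$$
We claim that $\psi\ne0$. If $\psi=0$, then (9) gives $YB_i=B_i^*Y'$ for all $i$. Then
$$Y\sum_iB_i^2=\sum_iB_i^*(Y-Q)B_i=\sum_iB_i^{*2}\,Y'-Q,$$
and so $YL=L^*Y'$. Since $B$ is integrable, this gives $F^*Y=Y'F$ in $L^1$. The constant Fourier coefficients give $Y=Y'$, so $Q=0$, a contradiction.

Since $Q=Y-SYT$, any two vectors $\xi,y$ satisfy
$$\langle Q\xi,y\rangle=\langle Y(1-T)\xi,y\rangle+\langle YT\xi,(1-S^*)y\rangle.\tag{10}$$
For our vectors this reads $\langle Q\xi,y\rangle=\langle Yy,y\rangle+O(\varepsilon)$. On the other hand, $T^*QT=Q$ and $T\xi=\xi-y$ give $2\operatorname{Re}\langle Q\xi,y\rangle=\langle Qy,y\rangle$. Hence
$$\langle(Y+Y^*-Q)y,y\rangle=O(\varepsilon).$$
By (8) and $\psi\ne0$, we get $\theta^2\lesssim\varepsilon\le\sqrt{2b\theta}$. Hence $\theta\lesssim b^{1/3}=t^{1/4}$.

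*Proof of (c).* Let $\Pi$ be the projection onto $\mathbb C^n\otimes\Omega$. Then $\Pi T=\Pi S^*=0$, so $\Pi=\Pi(1-S^*)(1-T)$. By (b),
$$\tau(e_t)=\operatorname{Tr}(\Pi e_t\Pi)\le n\|\Pi e_t\|^2\lesssim t.$$

*Proof of (d).* Put $\delta=1-r=t^\gamma$. Both $S$ and $T$ are power bounded, so $\|F_r\|\lesssim\delta^{-2}$. This is the claim for an edge.

For a cusp, take a unit vector $\zeta$. Put $y=(1-rS)^{-1}\zeta$ and $\xi=(1-rT)^{-1}y=F_r\zeta$. Then $\|y\|\le\delta^{-1}$ and $\|\xi\|\lesssim\delta^{-2}$. Hence
$$\|(1-T)\xi\|=\|y-\delta T\xi\|\lesssim\delta^{-1},\qquad\|(1-S)y\|=\|\zeta-\delta Sy\|\le2.$$
By (7), $\|(1-S^*)y\|\lesssim\delta^{-1/2}$. Using $rT\xi=\xi-y$ and $T^*QT=Q$, and then (10), we obtain
$$(1-r^2)\langle Q\xi,\xi\rangle\le2\operatorname{Re}\langle Q\xi,y\rangle\lesssim\delta^{-2}+\delta^{-1/2}\|\xi\|.$$
Thus $\|\xi\|^2\lesssim\delta^{-3}=t^{-3/2}$.

*Proof of (e).* Part (c) gives $N_F(\lambda)\lesssim\lambda^{-2/(1+\gamma)}$, so $\kappa(F)\le\gamma$. Since $\|B^k\|_2^2=n$ for every $k$, we have $\tau(F_r^*F)=n/\delta$ and $\|F_r\|_2^2\le n/\delta$. By (d) and Lemma 4(b), $\kappa(F)\ge\gamma$. ∎

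## 5. Two critical blocks

**Proposition 10.** *Let $B',B''$ be critical integrable tuples of weights $\gamma',\gamma''$. Let $g$ be a matrix over $L^{1+}$ with*
$$\hat g=(1-B')^{-1}C\,(1-B'')^{-1},$$
*where $C$ is decaying. Then either $\kappa(g)\le\max(\gamma',\gamma'')$ or $\kappa(g)=\gamma'+\gamma''$.*

*Proof.* We mark the objects attached to $B'$ and $B''$ by primes, and we put $\gamma=\gamma'+\gamma''\le1$. After similarities we may assume that
$$\sum_iB_i'^*B_i'=1,\qquad\sum_iB_i''B_i''^*=1.$$
Then $T'$ and $S''^*$ are isometries. On series, left multiplication by $B'$ and right multiplication by $B''$ preserve $\|\cdot\|_2$.

For decaying $A$ and $0\le r',r''<1$, let
$$x_{r',r''}(A)=W\big((1-r'B')^{-1}A(1-r''B'')^{-1}\big).$$
By (3),
$$\begin{aligned}x_{r',r''}(A)={}&(1-r'T')^{-1}A(l)F''_{r''}+F'_{r'}A(l^*)(1-r''S'')^{-1}\\&+(1-r'T')^{-1}A^\circ(1-r''S'')^{-1}.\end{aligned}\tag{11}$$
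Equivalently, $x_{r',r''}(A)=F'_{r'}\,X_{r',r''}(A)\,F''_{r''}$, where
$$X_{r',r''}(A)=(1-r'S')A(l)+A(l^*)(1-r''T'')+(1-r'S')A^\circ(1-r''T'').\tag{12}$$
In particular $X_{r',r''}(A)$ is a matrix over $\mathcal M$. By norm continuity this remains true when $r'$ or $r''$ equals $1$.

Let $\mathcal I$ be the space of series $(1-B')Y_1+Y_2(1-B'')$ with $Y_1,Y_2$ decaying. We write $\equiv$ for congruence modulo $\mathcal I$.

**Step 1: only the class of $C$ modulo $\mathcal I$ matters.** As $r\uparrow1$, we have
$$x_{0,r}(Y_1)+x_{r,0}(Y_2)\ \longrightarrow\ g_0:=X_{0,1}(Y_1)F''+F'X_{1,0}(Y_2)\quad\text{in }L^1.$$
So $\hat g_0=Y_1(1-B'')^{-1}+(1-B')^{-1}Y_2$. By Proposition 9(e), $\kappa(g_0)\le\max(\gamma',\gamma'')$. Adding an element of $\mathcal I$ to $C$ adds such a $g_0$ to $g$, which affects neither alternative. In particular, the first alternative holds if $C\equiv0$.

**Step 2: two normal forms.** We show that there are decaying series $D\equiv\tilde D\equiv C$, without constant terms, such that
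$$T'^*D(l)=0,\qquad\tilde D(l^*)S''^*=0.\tag{13}$$

Let $\partial$ be the adjoint of left multiplication by $B'$, that is,
$$(\partial A)[w]=\sum_iB_i'^*A[iw].$$
It is a contraction that lowers degrees by one, and $\partial(B'A)=A$. If $A$ has no constant term, then $\partial(AA')=(\partial A)A'$ and $(\partial A)(l)=T'^*A(l)$.

Put $A_k=\sum_{m\ge k}\partial^{m-k}C_m$. This is homogeneous of degree $k$, its norm decays exponentially in $k$, and $C_k=A_k-\partial A_{k+1}$. Therefore
$$C=A_0+\sum_{k\ge1}(A_k-\partial A_k)\equiv A_0+\sum_{k\ge1}(A_k-B'\partial A_k).$$
The last sum is annihilated by $\partial$. It remains to treat the constant $A_0$.

Consider the map $\Xi(Y)=\partial(YB'')=\sum_i B_i'^*YB_i''$ on scalar matrices. It is a Hilbert–Schmidt contraction. Its Cesàro means therefore converge to a projection $\Xi_\infty$ whose kernel is the range of $1-\Xi$. Since $\hat g_n=\sum_{j+m+k=n}B'^jC_mB''^k$, dominated convergence gives
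$$\frac1n\partial^n\hat g_n=\frac1n\sum_{m+k\le n}\Xi^k(\partial^mC_m)\longrightarrow\Xi_\infty(A_0).$$
If this limit were nonzero, then $\|\hat g_n\|_2\gtrsim n$ for large $n$, contradicting Lemma 4(a). Hence $A_0=\Xi(Y)-Y$ for some $Y$. So $A_0\equiv B'\Xi(Y)-YB''$, which has degree one and is annihilated by $\partial$.

We have found $D\equiv C$ without constant term and with $\partial D=0$. To find $\tilde D$, apply the same argument to $g^*$. Its Fourier series is $(1-B''^*)^{-1}C^\dagger(1-B'^*)^{-1}$, where $C^\dagger[w]=C[\bar w]^*$. The relation $A^\dagger(l)=A(l^*)^*$ turns the result into the second identity in (13).

From now on we assume that $C=D$, and we write
$$D(l^*)=\tilde D(l^*)+(1-S')Y_1(l^*)+Y_2(l^*)(1-S'').\tag{14}$$

Let $E=D(1-B'')^{-1}$. Then $E_0=0$, $\partial E_n=0$ and $E_n=E_{n-1}B''+D_n$. So
$$\big|\,\|E_n\|_2-\|E_{n-1}\|_2\,\big|\le\|D_n\|_2,$$
and $\|E_n\|_2$ converges exponentially fast. If its limit is $0$, then $E$ is decaying, so $D\equiv0$ and we are done. Assume that the limit is positive. We show that $\kappa(g)=\gamma$.

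**Step 3: $\kappa(g)\ge\gamma$.** Put $\delta'=1-r'=t^{\gamma'}$ and $\delta''=1-r''=t^{\gamma''}$. Let $A=\sum_mr''^mD_m$ and $x_t=x_{r',r''}(A)$. Then
$$\hat g=\sum_{j,n}B'^jE_n,\qquad\hat x_t=\sum_{j,n}r'^jr''^nB'^jE_n.$$
The series $B'^jE_n$ are pairwise orthogonal: two of them either have different degrees or different $j$, and $\partial E_n=0$. Hence
$$\tau(x_t^*g)\asymp\|x_t\|_2^2\asymp(\delta'\delta'')^{-1}=t^{-\gamma}.$$

We now bound the three terms of (11) in operator norm.

For the first term, $T'^*A(l)=0$, so the operators $T'^jA(l)$ have orthogonal ranges. Thus $\|(1-r'T')^{-1}A(l)\|\lesssim\delta'^{-1/2}$, and the first term is $O(\delta'^{-1/2}\|F''_{r''}\|)$.

For the second term, use $A(l^*)=D(l^*)+O(\delta'')$ and (14). The same orthogonality argument, applied to the adjoint, gives
$$\|\tilde D(l^*)(1-r''S'')^{-1}\|\lesssim\delta''^{-1/2}.$$
For any power bounded $S$, the operator $(1-S)(1-rS)^{-1}=1-(1-r)S(1-rS)^{-1}$ is bounded uniformly in $r$. In particular $\|F'_{r'}(1-S')\|\lesssim\delta'^{-1}$. So the second term is $O(\delta''^{-1/2}\|F'_{r'}\|+t^{-\gamma})$.

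The third term is $O(t^{-\gamma})$.

By Proposition 9(d) and $\gamma\le1$, all these bounds are $O(t^{-(1+\gamma)/2})$. Lemma 4(b) gives $\kappa(g)\ge\gamma$. In particular $\gamma<1$.

**Step 4: $\kappa(g)\le\gamma$.** We have $L'_rx_{r,r}(D)L''_r=X_{r,r}(D)$, where $L_r$ denotes the pencil (6) of $rB$. Each Fourier coefficient of the left side involves only finitely many coefficients of $x_{r,r}(D)$, and these converge to the coefficients of $g$ as $r\uparrow1$. Hence $L'gL''=X:=X_{1,1}(D)$, that is, $g=F'XF''$.

By (12), (13) and (14),
$$\begin{aligned}X={}&(1-S')(1-T'^*)D(l)+\tilde D(l^*)(1-S''^*)(1-T'')\\&+(1-S')\big(D^\circ+Y_1(l^*)\big)(1-T'')+Y_2(l^*)L''.\end{aligned}\tag{15}$$
Let $e'_t$ and $e''_t$ be the projections of Proposition 9 for $B'^*$ and $B''$. Both tuples have the normalization required there. Taking adjoints in the first case, we get
$$\|e'_t(1-S')\|\lesssim t^{1/4},\qquad\|e'_t(1-S')(1-T'^*)\|\lesssim t^{1/2},$$
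$$\|(1-T'')e''_t\|\lesssim t^{1/4},\qquad\|(1-S''^*)(1-T'')e''_t\|\lesssim t^{1/2},\qquad\|L''e''_t\|\le t^{1/2}.$$
Applying these bounds to the four terms of (15) gives $\|e'_tXe''_t\|\lesssim t^{1/2}$.

The projections $e'_t$ and $e''_t$ are spectral projections of $|L'^*|$ and $|L''|$, so
$$\|F'(1-e'_t)\|^2\le t^{-1-\gamma'},\qquad\|(1-e''_t)F''\|^2\le t^{-1-\gamma''}.$$
They have trace $O(t)$ by Proposition 9(c). Lemma 5 gives $\kappa(g)\le\gamma$. ∎

## 6. Proofs of the main results

### 6.1 The classification for semicirculars

Let $f$ be a matrix over $\mathcal D(s)$ with $N_f(\lambda)=o(1/\lambda)$. By Lemma 6, $f\in L^{1+}$. It suffices to prove that
$$f\text{ is bounded}\qquad\text{or}\qquad\kappa(f)\in\{\tfrac13,\tfrac12,\tfrac23,\tfrac56\}.\tag{16}$$
Indeed, in the second case $f\notin L^2$. Lemma 6 then gives $N_f(\lambda)\sim c\lambda^{-\alpha}$, and necessarily $\alpha=2/(1+\kappa(f))$.

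It is enough to prove (16) for each nonzero entry of $f$. By Lemma 7, it is enough to prove it for $F=F_B$, where $B$ is an integrable tuple. Put $B$ in the form of Lemma 8, and use double subscripts for blocks. Both $L$ and $F$ are block upper triangular, and $L_{11},L_{33},L_{55}$ have bounded inverses. If blocks $2$ and $4$ are both absent, then $F$ is bounded.

Otherwise, use $LF=FL=1$. For $j\le k$ we get
$$F_{jk}=L_{jj}^{-1}\Big(\delta_{jk}-\sum_{j<m\le k}L_{jm}F_{mk}\Big)\quad(j\text{ odd}),$$
$$F_{jk}=\Big(\delta_{jk}-\sum_{j\le m<k}F_{jm}L_{mk}\Big)L_{kk}^{-1}\quad(k\text{ odd}).$$
Induction on $k-j$ shows that
$$\kappa(F)=\max\{\kappa(F_{22}),\kappa(F_{44}),\kappa(F_{24})\},$$
where absent blocks are omitted.

Each critical summand of $B_{22}$ or $B_{44}$ is integrable, since its series is the Fourier series of a diagonal block of $F$. By Proposition 9(e), $\kappa(F_{22})$ and $\kappa(F_{44})$ are the largest weights that occur in $B_{22}$ and $B_{44}$. Finally,
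$$\hat F_{24}=(1-B_{22})^{-1}\big(B_{24}+B_{23}(1-B_{33})^{-1}B_{34}\big)(1-B_{44})^{-1},$$
and the middle factor is decaying. So Proposition 10 applies to each sub-block of $F_{24}$ indexed by a pair of critical summands.

It follows that $\kappa(F)$ is a weight or a sum of two weights. Since $\kappa(F)<1$, this proves (16).

### 6.2 Haar unitaries

We show that a Haar unitary can be written as a rational function of semicirculars.

Let $c_1,c_2$ be free standard circular elements. By Haagerup and Schultz [HS, Theorem 5.2 and its proof], $a=c_1c_2^{-1}$ is $R$-diagonal, and $|a|^2$ has density $1/(\pi\sqrt y\,(1+y))$. So $a$ has the $*$-distribution of $v|a|$, with $v$ a Haar unitary free from $|a|$. The symmetrized law $\tilde\mu_{|a|}$ is the standard Cauchy law.

For a bounded $R$-diagonal element $b$, the alternating free cumulants of $(b,b^*)$ are the even free cumulants of $\tilde\mu_{|b|}$, and the other cumulants vanish [NS, Lectures 11 and 15]. Hence $b+b^*$ has law $\tilde\mu_{|b|}\boxplus\tilde\mu_{|b|}$. This extends to $a$ by truncating $|a|$, since $\boxplus$ is weakly continuous [BV].

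The free convolution of two standard Cauchy laws is the Cauchy law of scale $2$ [BV]. Thus $h=(a+a^*)/2$ is standard Cauchy, and $(h-\mathrm i)(h+\mathrm i)^{-1}$ is a Haar unitary in $\mathcal D(s_1,\dots,s_4)$.

Taking $d$ free copies gives a trace-preserving embedding $W^*(u)\to W^*(s_1,\dots,s_{4d})$ that sends each $u_i$ to a rational function. Its extension to $L^0$ maps $\mathcal D(u)$ into $\mathcal D(s_1,\dots,s_{4d})$ and preserves $N_f$. So the classification, and also Lemma 6, hold for $\mathcal D(u)$.

### 6.3 All four exponents occur

**The exponent $3/2$.** The semicircle and Kesten–McKay densities vanish like a square root at their endpoints. So $(2-s_1)^{-1}$ and $(2\sqrt3-u_1-u_1^*-u_2-u_2^*)^{-1}$ have exponent $3/2$. These are the examples in [M2].

**The exponent $4/3$.** Let $a$ be $R$-diagonal and $\lambda>0$. Then
$$\tilde\mu_{|\lambda-a|}=\tilde\mu_{|a|}\boxplus\tfrac12(\delta_\lambda+\delta_{-\lambda})$$
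by [HL, HS]. Write the Cauchy transform of this measure at $\mathrm i\eta$ as $-\mathrm iv$, with $v>0$. For $f=(\lambda-a)^{-1}$ we have $\varphi_f(\eta)=\eta v$.

Take $a=c_0$ and $\lambda=1$. Then $\tilde\mu_{|a|}$ is the semicircle law, and subordination gives $v=(\eta+v)/(1+(\eta+v)^2)$. Thus $v(\eta+v)^2=\eta$, and $v\sim\eta^{1/3}$.

Take $a=u_1+u_2$ and $\lambda=\sqrt2$. Then $\tilde\mu_{|a|}$ is the arcsine law on $[-2,2]$. Subordination gives $w_1,w_2>0$ with
$$1/v=\sqrt{w_1^2+4}=w_2+2/w_2=w_1+w_2-\eta.$$
Write $w_1=1/y-y$ with $0<y<1$. Then $1/v=y+1/y$, $w_2=2y+\eta$, and $y(y+\eta)(2y+\eta)=\eta$. So $v\sim(\eta/2)^{1/3}$.

In both cases Lemma 6 gives the exponent $4/3$.

**The exponents $6/5$ and $12/11$.** Let $f',f''$ be rational functions affiliated with free subalgebras. Suppose that they have exponents $2/(1+\gamma')$ and $2/(1+\gamma'')$, with $\gamma=\gamma'+\gamma''<1$. We claim that $\kappa(f'f'')=\gamma$.

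Let $e'_t$ be the spectral projection of $|f'|$ for $(t^{-(1+\gamma')/2},\infty)$, and let $e''_t$ be that of $|f''^*|$ for $(t^{-(1+\gamma'')/2},\infty)$. These are free projections of trace $\asymp t$. By the law of a product of free projections [VDN],
$$\|e'_te''_t\|\le\tau(e'_t)^{1/2}+\tau(e''_t)^{1/2}\lesssim t^{1/2},\qquad\|e'_te''_t\|_2^2=\tau(e'_t)\tau(e''_t)\asymp t^2.$$
Lemma 5 gives $f'f''\in L^{1+}$ and $\kappa(f'f'')\le\gamma$.

Conversely, let $f'f''\in L^p$ with $1<p\le2$. From $e'_te''_t=(e'_tf'^{-1})(f'f'')(f''^{-1}e''_t)$ we get $\|e'_te''_t\|_p\lesssim t^{1+\gamma/2}$. Therefore
$$t^2\lesssim\|e'_te''_t\|^{2-p}\,\|e'_te''_t\|_p^p\lesssim t^{1+p(1+\gamma)/2},$$
and so $2/p-1\ge\gamma$. This proves the claim.

The pairs $(\gamma',\gamma'')=(\frac13,\frac13)$ and $(\frac13,\frac12)$ give the exponents $6/5$ and $12/11$. They use at most three semicirculars or four Haar unitaries.

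**Two generators suffice.** For unitaries this is clear, since the free group of rank two contains one of rank four.

For semicirculars, it is enough to find a unitary $v\in\mathcal D(s_1)$ with $\tau(v)=\tau(v^2)=0$. By the definition of freeness, $s_2$, $vs_2v^{-1}$ and $v^2s_2v^{-2}$ are then free semicirculars in $\mathcal D(s_1,s_2)$.

For a real continuous function $k$ on $[-2,2]$, put
$$v_k=\Big(\frac{1+\mathrm ik(s_1)}{1-\mathrm ik(s_1)}\Big)^2=e^{4\mathrm i\arctan k(s_1)},\qquad\Lambda(k)=(\tau(v_k),\tau(v_k^2))\in\mathbb C^2.$$
Choose $k_0$ so that $4\arctan k_0(s_1)$ is uniform on $[-\pi,\pi]$. Then $v_{k_0}$ is a Haar unitary and $\Lambda(k_0)=0$. Varying the phase by $2\operatorname{Re}(av_{k_0}^{-1}+bv_{k_0}^{-2})$ changes $\Lambda$ by $(\mathrm ia,2\mathrm ib)$ to first order. So the derivative of $\Lambda$ at $k_0$ is onto.

By density, this derivative is an isomorphism on some four-dimensional space $\mathcal E$ of real polynomials. By the implicit function theorem, every $k$ close to $k_0$ admits $q\in\mathcal E$ with $\Lambda(k+q)=0$. Take $k$ to be a polynomial, and put $v=v_{k+q}$. This completes the proof of Theorem 1. ∎

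### 6.4 The corollaries

If $N_f(\lambda)\sim c\lambda^{-\alpha}$, then $f\in L^p$ exactly when $p<\alpha$. Corollary 2 follows from this and Theorem 1.

For Corollary 3, restriction to a free subgroup of finite index multiplies $m_A$ by the index. So we may assume that $A\neq0$ is a matrix over $\mathcal D$. Take a rank factorization $A=GH$ over this skew field. Then $G$ and $H^*$ have left inverses, so $G^*G$ and $HH^*$ have no kernel and are invertible over $\mathcal D$. The Moore–Penrose inverse
$$f=H^*(HH^*)^{-1}(G^*G)^{-1}G^*$$
of $A$ is therefore a matrix over $\mathcal D$. It satisfies $N_f(1/\varepsilon)=m_A(\varepsilon)$, and Theorem 1 applies. ∎
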